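\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathrm{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\ALG}{\mathit{ALG}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\Hub}{\mathit{Hub}}
\newcommand{\Cen}{\mathit{Cen}}
\newcommand{\Net}{\mathit{Net}}
\newcommand{\Wide}{\mathit{Wide}}
\newcommand{\Narrow}{\mathit{Narrow}}
\newcommand{\mst}{\mathit{mst}}
\newcommand{\ch}{\mathrm{ch}}

\title{A Constant-Factor Approximation Algorithm for\\ Multistage Stochastic Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $k$-stage stochastic Steiner tree problem. Information about the terminals is revealed over $k$ stages, and edges may be bought in any stage at prices that are inflated over time. The best approximation guarantees known for this problem are $O(k)$ and $O(\log n)$. We give a randomized algorithm whose approximation ratio is an \emph{absolute constant}, independent of the number of stages, the size of the graph, and the inflation factors.

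The algorithm runs in polynomial time for any number of stages when the scenario tree is given explicitly. In the \emph{black-box} setting, where the distribution can only be sampled, it runs in polynomial time for every fixed number of stages. The network it builds is connected after every stage. It also yields a multistage guarantee in the budget model, in which the expected cost of each individual scenario is within a constant factor of its budget.
\end{abstract}

\section{Introduction}

Stochastic optimization with recourse models decisions that must be made while the input is only partly known. In the \emph{$k$-stage model}, information arrives in $k$ rounds according to a given distribution. After each round one may buy part of the solution. Prices rise from round to round, so one must choose between buying cheaply and buying with better information. The goal is to minimize the expected total cost. The distribution is either listed explicitly as a \emph{scenario tree}, or is available only through a \emph{black box} that samples from it.

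Rooted Steiner tree has been a basic test case for this model. A company must eventually connect its customers to a central office. Its forecast of who these customers will be improves each year, and each year the price of laying cable is multiplied by an inflation factor, which may itself be uncertain. Constant-factor approximations for $k=2$ were among the first results in the area~\cite{GPRS04,GRS04}. For general $k$, Gupta, P\'al, Ravi and Sinha~\cite{GPRS05} and Hayrapetyan, Swamy and Tardos~\cite{HST05} obtained $O(k)$-approximations, and tree embeddings~\cite{FRT04} give $O(\log n)$.

All the early multistage guarantees deteriorated with $k$; see the account in Swamy~\cite{Swamy08}. Swamy and Shmoys~\cite{SS06} asked whether this dependence can be removed, and Srinivasan~\cite{Sri07,BS18} removed it for set cover and vertex cover. To our knowledge, no guarantee better than $O(\min\{k,\log n\})$ has been published for Steiner tree.

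\medskip\noindent{\bf Our results.\ }
We give an $O(1)$-approximation algorithm for $k$-stage stochastic Steiner tree (Theorem~\ref{main}). The ratio is an absolute constant, and the running time is polynomial in the sizes of the graph and the scenario tree. Our network is connected at all times, so it follows that requiring connectivity after every stage raises the optimum by only a constant factor. This was known for two stages~\cite{GRS04}.

The algorithm needs only a few numerical statistics of the future, and these can be estimated by sampling. We thus obtain the same ratio in the black-box setting, in polynomial time for every fixed $k$ (Theorem~\ref{bb}). We also obtain a guarantee for each scenario separately, in expectation over the algorithm's coins (Theorem~\ref{budget}). Our constant is enormous and we have not tried to optimize it. The black-box running time is exponential in $k$, as in~\cite{SS12}.

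If the graph is a tree, the problem splits into one optimal stopping problem for each edge. In a general graph routes are not fixed, and there are two opposite ways to lose a factor of $k$. Suppose that each stage reveals the position of a long path of terminals at a finer resolution, and that the rise in price just offsets the gain in information. An eager algorithm buys a new approximation of the path in every stage, while the optimum waits and buys it once. Suppose instead that the path is known from the start, and that successive stages have side branches that need ever finer approximations of it. Now the optimum buys the path at once, while a lazy algorithm buys $k$ approximations.

Our algorithm is lazy about \emph{when} to buy and eager about \emph{what} to buy. To each ball that is far from the current network we attach an optimal stopping problem. We connect the ball with probability proportional to the loss that this problem would suffer from waiting one more stage. Whenever we do so, we also connect everything nearby whose stopping value is a constant fraction of the current price.

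The main tool in the analysis is a lower bound on the cost of an arbitrary solution (Theorem~\ref{marked}). It maintains a random partition of the graph into territories and charges each territory for a single shortest-path problem. Waiting increases this charge by enough to pay for refining the partition, so no loss accumulates over stages or over distance scales. The bound fails only near edges that the solution bought in earlier stages. We charge our purchases there to those edges, by showing that the demand near any fixed point decays geometrically. This last argument needs two auxiliary kinds of purchases. We show that they cost only a small fraction of the algorithm's \emph{own} total.

\medskip\noindent{\bf Related work.\ }
The $O(k)$ bounds of~\cite{GPRS05,HST05} use sampling and cost sharing. The same method gives $O(1)^k$ for multistage Steiner forest~\cite{GK15}. Swamy and Shmoys~\cite{SS12} solve multistage linear programs in the black-box setting for fixed $k$. Throughout, the inflation factor of a stage is common to all edges, as in~\cite{GPRS05}. Without this assumption even the two-stage problem is hard to approximate within any constant~\cite{RS06,GHK07}. Budget and robust models were introduced in~\cite{GRS04,DGRS05}, and Swamy~\cite{Swamy08} gave two-stage black-box algorithms for their risk-averse versions. Gupta, Nagarajan and Vazirani~\cite{GNV13} study a multistage robust model with cardinality-constrained scenarios.

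Several of our ingredients are classical. Connecting a ball once it has gathered enough demand goes back to~\cite{KM00,GMM00}, and selecting balls greedily by radius to~\cite{MP03}. Our layers are the moats of~\cite{AKR95,GW95}, and balls of random radius are used as in~\cite{Bartal96,CKR04}.

\section{Preliminaries}\label{prelim}

Let $G=(V,E)$ be a connected graph with $n$ vertices, positive edge lengths, and a root $o$. We regard each edge as a line segment and write $\Gamma$ for the resulting space of \emph{points}. Let $d$ be the shortest-path metric on $\Gamma$, let $B(x,r)$ be the closed ball of radius $r$, and let $|Y|$ be the length of $Y\subseteq\Gamma$.

The uncertainty is described by a finite scenario tree with $k$ levels. We say \emph{vertex} for $G$ and \emph{node} for the scenario tree. We write $v\succeq u$ if $v$ is $u$ or a descendant of $u$, and $\ch(u)$ for the children of $u$. Node $u$ is reached with probability $\pi_u$, and an edge bought there costs $\sigma_u$ times its length. Each leaf $\ell$ has a set $T_\ell\subseteq V$ of terminals.

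A \emph{solution} $X$ assigns an edge set $X_u$ to each node so that $X_{\preceq\ell}=\bigcup_{u\preceq\ell}X_u$ connects $T_\ell$ to $o$ for every leaf $\ell$. Its cost is $\cost(X)=\sum_u w_u|X_u|$, where $w_u=\pi_u\sigma_u$. In Section~\ref{algo} the $w_u$ may be arbitrary positive numbers. We fix an optimal solution $X^*$, of cost $\OPT$.

\paragraph{Stopping values.} Let $Y\subseteq\Gamma$. At a leaf, set $g_\ell(Y)=2w_\ell$ if $Y$ meets $T_\ell$, and $g_\ell(Y)=0$ otherwise. At an internal node, set $g_u(Y)=\sum_{v\in\ch(u)}f_v(Y)$. At every node, set
\[
f_u(Y)=\min\{w_u,\,g_u(Y)\},\qquad h_u(Y)=\min\Bigl\{1,\ \frac{g_u(Y)-f_u(Y)}{w_u}\Bigr\}.
\]
Thus $f_u(Y)$ is the optimal cost, from $u$ onward, of buying one unit-length edge that is needed exactly when $Y$ contains a terminal. The number $h_u(Y)$ is the relative loss from waiting at $u$. The functions $f_u$, $g_u$, $g_u-f_u$ and $h_u$ are nondecreasing in $Y$ and depend only on $Y\cap V$. If $h_u(Y)>0$ then $f_u(Y)=w_u$.

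\paragraph{Flows.} For $Z\subseteq\Gamma$ and $r>0$, let $\Lambda_u(Z,r)$ be the maximum of $\sum\mu_{\ell,t}$ over nonnegative \emph{flows} $\mu$, indexed by leaves $\ell\succeq u$ and terminals $t\in T_\ell\cap Z$, subject to
\begin{equation}\label{flow}
\sum_{\ell\succeq v}\ \sum_{t\in B(z,r)}\mu_{\ell,t}\le w_v\qquad\text{for all } v\succeq u,\ z\in V .
\end{equation}
This is large when $Z$ contains many separate demands, each of which has to be paid for on its own.

\begin{claim}\label{lp}
(a) $\Lambda_u(Z,r)\ge f_u(Z)$.
(b) If $u$ is internal, $\eta\ge0$, and $g_u(Z\cap B(z,r))\le(1+\eta)w_u$ for all $z\in V$, then $\sum_{v\in\ch(u)}\Lambda_v(Z,r)\le(1+\eta)\Lambda_u(Z,r)$.
\end{claim}

\begin{proof}
By induction from the leaves, there is a flow of total $f_u(Z)$ that puts at most $w_v$ below each node $v$. This gives (a). Also by induction, every feasible flow at $v$ puts at most $f_v(Z\cap B(z,r))$ on $B(z,r)$. So the union of optimal flows of the children, divided by $1+\eta$, is feasible at $u$.
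\end{proof}

\section{The algorithm}\label{algo}

Fix the constants
\[
\e=10^{-12},\qquad M=6400/\e,\qquad \theta=10^{-11}\e/M .
\]
We process the scenario tree from the top down. We write $F$ for the connected subgraph bought so far on the current path, initially $\{o\}$, and $D(x)=d(x,F)$. Each child starts with the $F$ left by its parent. At node $u$ we execute the following three steps, using fresh random choices.

\begin{description}
\item[A1 (hubs).] While some vertex $q\notin F$ has
$\Lambda_u\bigl(B(q,10^4\e D(q)),\ \e D(q)/100\bigr)>Mw_u$,
call $q$ a \emph{hub} and buy a shortest path from $q$ to $F$. Let $D_u$ denote the function $D$ at the end of this step.

\item[A2 (centers).] Draw $U_u$ uniformly from $(0,1)$. Independently, declare $u$ \emph{wide} with probability $\theta$, and \emph{narrow} otherwise. Let $\kappa=100\e$ if $u$ is wide and $\kappa=3\e$ if it is narrow. A vertex $q\notin F$ is a \emph{candidate} if
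$h_u\bigl(B(q,\kappa D_u(q))\bigr)>U_u/2$.
Greedily choose a maximal set $Q_u$ of candidates, called \emph{centers}, such that distinct $q,q'\in Q_u$ satisfy
$d(q,q')>2\cdot10^5\e\max\{D_u(q),D_u(q')\}$.
Buy a shortest path from each center to $F$.

\item[A3 (net).] For $z\in V$, let $R(z)$ be the least $\rho$ with $f_u(B(z,\rho))\ge w_u/4$, or $\infty$ if there is none. Call $z$ \emph{eligible} if $R(z)\le\e D_u(z)/16$ and $d(z,q)\le10^6\e D_u(q)$ for some center $q$. Scan the eligible vertices in nondecreasing order of $R$, and keep $z$ if it is at distance more than $16R(z)$ from all vertices kept so far. Connect the set $N_u$ of kept vertices to $F$ by a minimum spanning tree, treating $F$ as one point.
\end{description}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the algorithm returns a feasible solution of expected cost at most $C\cdot\OPT$. It runs in time polynomial in the sizes of $G$ and the scenario tree. The edges bought up to any node form a connected subgraph containing $o$.
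\end{theorem}

\paragraph{Analysis.} We use the tests in A1 and A3 only through the following weaker properties. They leave room for the sampling errors of Section~\ref{blackbox}.
\begin{description}
\item[(P1)] The value $\Lambda_u$ tested in A1 is at least $Mw_u/2$ for each hub. At the end of A1 it is at most $2Mw_u$ for each vertex outside $F$.
\item[(P2)] $f_u(B(z,R(z)))\ge w_u/5$ if $R(z)$ is finite, and $f_u(B(z,\rho))<w_u/3$ for $\rho<R(z)$.
\end{description}
Since $D$ is 1-Lipschitz, its values at points within distance $10^7\e D(x)$ of $x$ agree up to a factor of $1.01$. We use this without comment.

Let $\ALG$ be the cost of the solution and $\Hub$ the cost of step A1. Let $\Cen=\sum_uw_u\sum_{q\in Q_u}D_u(q)$, and split it as $\Wide+\Narrow$ according to the type of $u$. Let $\Net=\sum_uw_u\,\mst_u$, where $\mst_u$ is the length of a minimum spanning tree on $N_u$ and $F$, with $F$ taken at the end of A1. Then $\ALG\le\Hub+\Cen+\Net$. We prove the following four bounds, in which $O(\cdot)$ hides absolute constants.

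\begin{lemma}\label{hub} $\Hub\le\ALG/4$. \end{lemma}
\begin{lemma}\label{net} $\E[\Net]\le1.6\cdot10^8\,\E[\Cen]+O(\OPT)$. \end{lemma}
\begin{lemma}\label{wide} $\E[\Wide]\le(15\,\theta M/\e)\,\E[\ALG]$. \end{lemma}
\begin{lemma}\label{narrow} $\E[\Narrow]=O(\OPT)$. \end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Feasibility follows from Claim~\ref{settle} below, and connectivity is clear. Each iteration of A1 adds a vertex to $F$, and each test is a linear program of polynomial size. Since $\theta M/\e=10^{-11}$, the four lemmas give
\[
\E[\ALG]\le\tfrac14\E[\ALG]+2\cdot10^8\cdot15\cdot10^{-11}\,\E[\ALG]+O(\OPT).
\]
Hence $\E[\ALG]=O(\OPT)$.
\end{proof}

\subsection{The demand near a point}

Say that a point $p$ is \emph{settled} at $u$ if $h_u(B(p,\e D_u(p)))>U_u/2$, or if $u$ is wide and $h_u(B(p,42\e D_u(p)))>U_u/2$.

\begin{claim}\label{settle}
If $p$ is settled at $u$, then at the end of $u$ either $p\in F$ or $f_u(B(p,42\e D(p)))<w_u/3$. In particular, at the end of a leaf all its terminals lie in $F$.
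\end{claim}

\begin{proof}
Assume $D_u(p)>0$. The ball that settles $p$ contains a vertex $z_0$ and lies in $B(z_0,\kappa D_u(z_0))$. So $z_0$ is a candidate, and by maximality some center $q$ has $d(p,q)\le3\cdot10^5\e D_u(q)$.

Let $D'\le d(p,q)$ be the final value of $D(p)$, and let $\rho=42\e D'$. Suppose that $D'>0$ and $f_u(B(p,\rho))\ge w_u/3$. This ball contains a vertex $z$, and (P2) gives $R(z)\le2\rho\le\e D_u(z)/16$. So $z$ is eligible and ends within distance $16R(z)$ of $F$. Then $D'\le33\rho<D'$, a contradiction.

At a leaf $\ell$, every ball around a terminal has $h_\ell=1$ and $f_\ell=w_\ell$. This gives the last statement.
\end{proof}

From now on $p$ denotes a point that is not a vertex; the vertices have total length zero. Let $S_p=B(p,\e D(p))$. This ball shrinks as $F$ grows, and it contains no vertex once $p\in F$. Let $\delta_u(p)\ge0$ be the amount by which $f_u(S_p)$ decreases while node $u$ is processed.

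\begin{lemma}\label{decay}
For every node $v$ we have $\E\sum_{u\succeq v}\delta_u(p)\le4w_v$. Also, $f_\ell(S_p)=0$ at the end of every leaf $\ell$.
\end{lemma}

\begin{proof}
At a leaf, either $S_p$ contains no terminal after A1, or $p$ is settled. In both cases the final value is $0$.

In passing from the end of an internal node $u$ to its children, the total value of $S_p$ increases by $I_u=g_u(S_p)-f_u(S_p)$. Condition on the state at the end of A1, and let $h=h_u(S_p)$ at that time. If $p$ is settled then $I_u=0$. Otherwise $h<1/2$ and $I_u\le w_uh$. The point is settled with probability at least $\min\{1,2h\}$, and if it is settled and $h>0$ then $\delta_u(p)\ge2w_u/3$. Hence $\E[I_u]\le\frac34\E[\delta_u(p)]$. By telescoping, $\sum_{u\succeq v}\delta_u(p)\le w_v+\sum_{u\succeq v}I_u$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{hub}}

The flow that certifies a hub points to later purchases that are much more expensive than the hub. We arrange that each of these is charged only once.

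Fix all random choices and let $\alpha=10^4\e$. Write a hub as $A=(u,q,\Delta)$, where $\Delta$ is the length of the path bought. The hubs on a root-to-leaf path are ordered by time of purchase. The \emph{zone} of $A$ is $B(q,2\alpha\Delta)$. It is disjoint from $F$ just before $A$ is bought.

The \emph{owner} of a purchased point $x$ is the last hub on the path whose zone contains $x$, if there is one. No hub bought after $x$ has $x$ in its zone, so the owner is determined when $x$ is bought. The \emph{predecessor} of a hub $A'=(u',q',\Delta')$ is the last earlier hub $A=(u,q,\Delta)$ with $d(q,q')\le4\alpha\Delta$, if there is one. We then call $A'$ a \emph{successor} of $A$. Since $q$ is already in $F$, we have $\Delta'\le4\alpha\Delta$.

We claim that if $x$ lies in the zone of $A$ but is owned by a later hub, then $x\in B(q',5\alpha\Delta')$ for some successor $A'$ of $A$. Let $A_1$ be the owner and let $A_{i+1}$ be the predecessor of $A_i$. By induction $d(x,q_i)\le5\alpha\Delta_i$, because $20\alpha^2+4\alpha\le5\alpha$. As long as $A_i$ is later than $A$, we have
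\[
\Delta_i\le d(q_i,q)\le5\alpha\Delta_i+2\alpha\Delta,
\]
and so $d(q_i,q)\le4\alpha\Delta$. Thus $A_{i+1}$ exists and is not earlier than $A$. The sequence therefore reaches $A$, which proves the claim.

Let $r=\e\Delta/100$, and let $\mu$ be a flow of total at least $Mw_u/2$ for $A$, as given by (P1). Consider a pair $(\ell,t)$ in its support. The final network of $\ell$ connects $t$ to $o$, so it has a point at every distance $s\le r/4$ from $t$. These points lie in the zone of $A$. Each is owned by $A$ or lies in the ball $B(q',5\alpha\Delta')$ of a successor. Such a ball accounts for an interval of values $s$ of length at most $10\alpha\Delta'$, and its center is within distance $r/4+20\alpha^2\Delta\le r/2$ of $t$. Hence, on the path to $\ell$,
\[
\frac r4\le\bigl|\{x\in B(t,r/4): x\text{ is owned by }A\}\bigr|+\sum_{\substack{\text{successors }A'\\ d(q',t)\le r/2}}10\alpha\Delta' .
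\]
Multiply by $\mu_{\ell,t}$ and sum. By \eqref{flow}, the flow below a node $v$ whose terminals lie in any one ball of radius $r/2$ is at most $w_v$. Therefore
\[
\frac{M\e}{800}\,w_u\Delta\le(\text{cost of the points owned by }A)+10\alpha\sum_{\text{successors }A'}w_{u'}\Delta' .
\]
Each point has at most one owner and each hub at most one predecessor. Summing over $A$ gives $8\,\Hub\le\ALG+10\alpha\,\Hub\le2\,\ALG$. \qed

\subsection{Proof of Lemma~\ref{net}}

We surround each net by moats whose value pays for its spanning tree. The older moats that are in the way have small total width, so we can afford to delete them. Let $a=10^6\e$.

\paragraph{Layers.} Fix a node $u$. A \emph{$\tau$-cluster} is a component of the graph on $N_u$ that joins vertices at distance at most $\tau$. A pair $(K,\tau)$, where $K$ is a $\tau$-cluster, is \emph{local} if $\tau\le\e D_u(z)$ for all $z\in K$. It is a \emph{layer} if in addition $R(z)\le\tau/8$ for all $z\in K$. The \emph{width} of a set of pairs is $\frac14\int_0^\infty(\text{number of its pairs with parameter }\tau)\,d\tau$.

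By Kruskal's algorithm, $\mst_u$ is the integral over $\tau$ of the number of $\tau$-clusters $K$ with $\min_{z\in K}D_u(z)>\tau$. Each such cluster contains a local $\e\tau$-cluster. So the local pairs have width at least $\e\,\mst_u/4$.

Distinct $z,z'\in N_u$ satisfy $d(z,z')>16\max\{R(z),R(z')\}$. So a local pair that is not a layer has the form $(\{z\},\tau)$ with $\tau<8R(z)$, and then $(\{z\},\tau+8R(z))$ is a layer. Hence the layers of $u$ have width at least $\e\,\mst_u/8$.

The \emph{interior} of a layer is $\{x:d(x,K)<\tau/4\}$, and its \emph{boundary} is $\{x:d(x,K)=\tau/4\}$. On the boundary we have $d(x,N_u)=\tau/4$, and all nearest points of $N_u$ lie in $K$. So different layers of $u$ have disjoint boundaries. Since $d(\cdot,N_u)$ is piecewise linear with slopes $\pm1$ along edges,
\begin{equation}\label{coarea}
\text{the layers whose boundaries meet a set $Y$ have width at most $|Y|$.}
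\end{equation}
Every boundary lies in $B(q,1.1aD_u(q))$ for some center $q$.

\paragraph{The potential.} Along each path we maintain a set of \emph{live} layers. Each is either \emph{open} or \emph{anchored} at a point. After step A1 at node $u$ we do the following.
\begin{enumerate}
\item Remove the open layers whose boundary meets $X^*_u$.
\item For each center $q$, delete all live layers whose boundary meets $Y_q=B(q,2aD_u(q))$.
\item Add the layers of $u$. If the boundary of a new layer meets $X^*_{\preceq u}$, anchor the layer at a point of the intersection. Otherwise it is open.
\end{enumerate}
Step 2 keeps the boundaries of live layers disjoint, so \eqref{coarea} holds for the live layers together. The \emph{value} of an open layer at node $u$ is $f_u$ of its interior. The value of a layer anchored at $p$ is $f_u(S_p)$. The potential is the integral of value with respect to width.

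Every new layer has value at least $w_u/5$. For an open layer this holds because its interior contains a ball $B(z,R(z))$. An anchor $p$ is at distance $\tau/4$ from some $z\in K$, and then $B(z,R(z))\subseteq B(p,3\tau/8)\subseteq S_p$. So step 3 adds at least $\e w_u\,\mst_u/40$ to the potential.

Passing from a node to its children does not decrease the total potential. At the end of a leaf the potential is zero. Indeed, anchored layers have value zero by Lemma~\ref{decay}. An open layer has no terminal in its interior, because $X^*$ does not meet its boundary and $o$ lies outside it. So the total amount added is at most the total amount lost.

By \eqref{coarea}, step 1 loses at most $\OPT$ in all. By \eqref{coarea} and Lemma~\ref{decay}, the shrinking of the balls $S_p$ loses at most $4\,\OPT$ in expectation.

It remains to bound step 2. Consider a center $q'$ at node $u'$, and let $\Delta'=D_{u'}(q')$. Let $u\prec u'$ be the last node that created a layer which is still live and whose boundary meets $Y_{q'}$. The meeting point lies within distance $1.1aD_u(q)$ of a center $q$ of $u$. As $q\in F$, we get $\Delta'\le2a\Delta'+1.1aD_u(q)$, so $\Delta'\le1.2aD_u(q)$. Hence $Y_{q'}\subseteq Y_q$, and all older layers meeting $Y_{q'}$ were deleted at $u$.

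So only layers of $u$ matter. On $Y_{q'}$ the function $d(\cdot,N_u)$ varies by at most $4a\Delta'$. It is at least $\Delta'/2$ there, because $N_u\subseteq F$. Two layers with the same $\tau$ cannot both meet $Y_{q'}$, since their clusters would be within distance $\tau/2+4a\Delta'\le\tau$. Thus the layers deleted for $q'$ have width at most $4a\Delta'$, and each has value at most $w_{u'}$. Altogether,
\[
\frac{\e}{40}\,\E[\Net]\le4a\,\E[\Cen]+5\,\OPT. \tag*{\qed}
\]

\subsection{A lower bound from marked balls}

We now prove the main tool for Lemmas~\ref{wide} and~\ref{narrow}. Call an object \emph{adapted} if its value at each node $u$ depends only on the algorithm's random choices at $u$ and its ancestors.

\begin{theorem}\label{marked}
Let $X$ be an adapted solution. Suppose that at each node $u$ an adapted finite set of balls $B(q,r)$, with $r>0$, is \emph{marked}, and that the following hold.
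\begin{enumerate}
\item[(i)] $h_u(B(q,r))>U_u/2$.
\item[(ii)] $o\notin B(q,5r)$ and $|X_{\prec u}\cap B(q,5r)|\le r$.
\item[(iii)] If two balls marked on one root-to-leaf path have $d(q,q')\le40\max\{r,r'\}$, then they are marked at different nodes, and the later radius is at most a tenth of the earlier one.
\end{enumerate}
Then $\E\sum_uw_u\sum_{B(q,r)\text{ marked at }u}r\le27\,\E[\cost(X)]$.
\end{theorem}

\begin{proof}
Along each path we maintain a partition of $\Gamma$ into \emph{territories} $K_i$, starting with the single territory $\Gamma$. Give each marked ball $B(q,r)$ an independent radius $R$, uniform in $[5r,10r]$. Call the ball \emph{padded} if $B(q,10r)$ lies in one territory when its node is reached. At each node, independently with probability $1/20$, we \emph{carve}: for every padded ball marked there, $B(q,R)$ becomes a new territory and is removed from the old one. These new territories are disjoint by (iii). All these choices belong to the analysis and do not affect the algorithm.

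Given the algorithm's choices, each marked ball is padded with probability at least $1/2$. To see this, note that it can fail only if some earlier marked ball $B(q_0,r_0)$ has $|R_0-d(q,q_0)|\le10r$. By (iii) this requires $r\le r_0/10$, and it then has probability at most $4r/r_0$. Any two earlier balls for which it is possible have centers within $22$ times the larger radius, so their radii differ by a factor of at least $10$. The failure probability is thus at most $4(10^{-1}+10^{-2}+\cdots)<1/2$.

At the start of node $u$, let $\psi_i(x)$ be the minimum of $|(P\cap K_i)\setminus X_{\prec u}|$ over simple paths $P$ from $x$ to $o$. This function is 1-Lipschitz. Define
\[
\Phi_u=\sum_i\int_0^\infty f_u(\{\psi_i>s\})\,ds .
\]
We pass from $\Phi_u$ to the potentials of the children in three steps.

\emph{Waiting.} Replace $f_u$ by $\bar g_u=\min\{g_u,2w_u\}=f_u+w_uh_u$. Let $W_i$ be the maximum, over the balls marked at $u$, of the minimum of $\psi_i$ on the ball; let $W_i=0$ if no ball is marked. If $W_i>s$, then $\{\psi_i>s\}$ contains a marked ball, so $U_u<2h_u(\{\psi_i>s\})$ by (i). The functions $\psi_i$ are independent of $U_u$. Hence this step increases the potential by at least $\frac12w_u\E[\sum_iW_i]$ in expectation.

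\emph{Carving.} Suppose that we carve, and let $B(q,r)$ be a padded ball in $K_i$. A simple path from $B(q,r)$ to $o$ has length at least $4r$ inside $B(q,5r)$, of which at most $r$ lies in $X_{\prec u}$. So $W_i\ge3r$. For the same reason, the function $\psi$ of the new territory is at least $3r$ on $B(q,r)$. Since $\bar g_u(B(q,r))\ge w_u$, the new territory contributes at least $3rw_u$.

Let $\psi_i'$ be the function of the old territory after carving, and take an optimal path for $\psi'_i(x)$. If this path avoids the balls removed from $K_i$, then $\psi_i(x)\le\psi_i'(x)$. Otherwise let $y$ be its first point in such a ball $B(q,R)$. Then
\[
\psi_i(x)\le\psi'_i(x)+\psi_i(y)\le\psi'_i(x)+W_i+11r\le\psi_i'(x)+5W_i .
\]
So $\psi_i$ drops by at most $5W_i$ everywhere, and territory $i$ loses at most $10w_uW_i$. We carve with probability $1/20$, so the expected loss is covered by the gain from waiting.

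\emph{Buying.} Replace $X_{\prec u}$ by $X_{\preceq u}$. Each function drops by at most the length of $X_u$ in its territory. So the potential drops by at most $2w_u|X_u|$.

If $u$ is internal, the resulting quantity is at most $\sum_{v\in\ch(u)}\Phi_v$, because $\bar g_u\le g_u$. If $u$ is a leaf it is zero, because all the functions now vanish on the terminals. In both cases,
\[
\E\sum_{v\in\ch(u)}\Phi_v\ \ge\ \E[\Phi_u]+\frac3{40}\,w_u\,\E\sum_{\text{marked at }u}r\ -\ 2w_u\,\E|X_u| .
\]
Summing over $u$, and using that $\Phi$ is nonnegative at the top node, proves the theorem.
\end{proof}

\subsection{Proof of Lemma~\ref{wide}}

We first record what step A1 achieves: a ball suffers only a bounded loss from waiting before the network comes much closer to it.

\begin{lemma}\label{session}
Let $q$ be a vertex with $\Delta=D_u(q)>0$, and let $Z=B(q,10^4\e\Delta)$. Call a node $v\succeq u$ \emph{active} if $D_v(q)\ge\Delta/50$. Conditioned on all choices at $u$ and its ancestors,
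\[
\E\sum_{v\text{ active}}w_vh_v(Z)\le13Mw_u .
\]
\end{lemma}

\begin{proof}
Let $r=\e\Delta/100$, $\Lambda_v=\Lambda_v(Z,r)$ and $\eta_v=\max_{z\in V}h_v(Z\cap B(z,r))$. Suppose that $v$ is active and $\eta_v>U_v/2$. The maximizing $z$ has $3\e D_v(z)\ge r$, so it is a candidate. Then some center lies within distance $3\cdot10^5\e\Delta$ of $q$, and no descendant of $v$ is active.

We show by induction from the leaves that, if $v$ is active and $U_v$ has not yet been drawn, the expected sum over the subtree of $v$ is at most $4\Lambda_v-f_v(Z)$. This bound is nonnegative by Claim~\ref{lp}(a). We drop the subscript $v$ and the argument $Z$. Note that $\Lambda\ge f=w$ whenever $\eta>0$.

If $\eta\ge1/2$, the sum is $wh\le w\le4\Lambda-f$. If $\eta<1/2$ and $v$ is a leaf, then $Z$ contains no terminal and the sum is zero. Otherwise, the children contribute with probability at most $1-2\eta$. Using Claim~\ref{lp}(b) and $g\ge f+wh$, the expected sum is at most
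\[
wh+(1-2\eta)\bigl(4(1+\eta)\Lambda-f-wh\bigr)\le4\Lambda-f-4\eta\Lambda+2\eta(f+wh)\le4\Lambda-f .
\]

Finally, $u$ itself contributes at most $w_u$. If it has an active child then $\eta_u<1/2$. In that case Claim~\ref{lp}(b) and (P1) bound the rest of the sum by $6\Lambda_u\le12Mw_u$.
\end{proof}

Let $Q'_u$ be the set of centers that A2 would choose at $u$, with the same $U_u$, if $u$ were wide. Whether $u$ is wide is independent of this set. So
\[
\E[\Wide]=\theta\,\E\sum_uw_u\sum_{q\in Q_u'}D_u(q).
\]
Give each $q\in Q'_u$ the radius $r=100\e D_u(q)$. Going down the tree, mark $B(q,r)$ unless some ball $B(q_0,r_0)$ marked at an earlier node on the path has $d(q,q_0)\le40\max\{r,r_0\}$ and $r>r_0/10$. In that case \emph{assign} $q$ to one such ball.

Members of $Q'_u$ are more than $2000$ times the larger radius apart, so the marks satisfy (i) and (iii) of Theorem~\ref{marked}. Take $X$ to be the algorithm's own solution. Then (ii) holds because $B(q,5r)$ is disjoint from $F$. Hence
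\begin{equation}\label{self}
\E\sum_uw_u\sum_{q\text{ marked at }u}D_u(q)\le\frac{27}{100\e}\,\E[\ALG].
\end{equation}

Fix a ball $B(q_0,r_0)$ marked at $u$, let $\Delta=D_u(q_0)$, and apply Lemma~\ref{session} to $q_0$. Suppose that $q\in Q'_v$, with radius $r$, is assigned to this ball. From $D_v(q)\le\Delta+d(q,q_0)$ we get $r\le2r_0$. So $D_v(q)\le2\Delta$ and $d(q,q_0)\le80r_0$. It follows that $B(q,r)\subseteq Z$, and hence $h_v(Z)>U_v/2$. Since $r>r_0/10$, the node $v$ is active. Moreover, no other member of $Q'_v$ is assigned to the same ball, since the two would be within distance $160r_0<1600r$.

Given the past, the event $h_v(Z)>U_v/2$ has probability at most $2h_v(Z)$. So the vertices assigned to this ball contribute at most $2\Delta\cdot2\cdot13Mw_u=52Mw_u\Delta$ in expectation. With \eqref{self}, this gives
\[
\E[\Wide]\le\theta\cdot53M\cdot\frac{27}{100\e}\,\E[\ALG]\le\frac{15\,\theta M}{\e}\,\E[\ALG].\tag*{\qed}
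\]

\subsection{Proof of Lemma~\ref{narrow}}

Theorem~\ref{marked} does not pay for centers that lie near earlier edges of $X^*$. These centers involve a ball around a point of $X^*$ that is somewhat larger than $S_p$. The next lemma controls this larger ball, and it is the reason for having hubs and wide nodes.

\begin{lemma}\label{ring}
For every point $p\notin V$ and every node $v$, $\ \E\sum_{u\succeq v}w_u\,h_u\bigl(B(p,21\e D_u(p))\bigr)=O(w_v)$.
\end{lemma}

\begin{proof}
We consider only nodes $u\succeq v$ with $D_u(p)>0$, since the others contribute nothing. Let $B_j=B(p,2^j)$ for integers $j$. At any moment, the \emph{ring} is the set of $j$ with $\e D(p)\le2^j<42\e D(p)$. It has at most six elements. Let $J_u$ be the ring at the end of A1, and let $j(u)$ be its largest element. Then $2^{j(u)}\ge21\e D_u(p)$, so it suffices to bound $\E\sum_uw_uh_u(B_{j(u)})$.

Call $u$ \emph{full} if $f_u(S_p)\ge w_u/2$ at the end of A1. Such a node settles $p$ with probability at least $\theta h_u(B_{j(u)})$, and then $\delta_u(p)\ge w_u/6$. By Lemma~\ref{decay},
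\[
\Sigma:=\E\sum_{u\text{ full}}w_uh_u(B_{j(u)})\le24w_v/\theta .
\]

Say that $j$ \emph{retires} at the first node $u\succeq v$ on a path at which $j\in J_u$ and either
\begin{itemize}
\item $h_u(B_j)=1$, or
\item $u$ is not full and $h_u(B_j)>0$.
\end{itemize}
A node $u$ that is not full and has $h_u(B_{j(u)})>0$ lies at or below a node where $j(u)$ retires. If $j$ retires at $u_0$, apply Lemma~\ref{session} at $u_0$ to a vertex of $B_j$. Its ball $Z$ contains $B_j$, and every node $u\succeq u_0$ with $j\in J_u$ is active. So the nodes that are not full contribute at most $13M$ times the expected total weight of retirements, where a retirement at $u$ has weight $w_u$.

Retirements at full nodes have $h_u(B_{j(u)})=1$, so their expected weight is at most $6\Sigma$. For the others, consider the nonnegative potential
\[
\Psi=\sum_{j\text{ in the ring, not retired}}\bigl(f_u(B_j)-f_u(S_p)\bigr),
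\]
where $u$ is the current node. Initially $\Psi\le6w_v$. A retirement at a node $u$ that is not full decreases $\Psi$ by at least $w_u/2$. There are two ways in which $\Psi$ can increase.

First, $D(p)$ may decrease. An index that enters the ring had $B_j\subseteq S_p$ before. So every term, old or new, grows by at most the decrease in $f_u(S_p)$. The increase at node $u$ is therefore at most $6\delta_u(p)$.

Second, we may pass from $u$ to its children. A term then grows in total by at most $g_u(B_j)-f_u(B_j)$. Suppose that this is positive. We claim that $u$ is full and $h_u(B_j)<1$. If $j\in J_u$, this holds because $j$ has not retired. If $j\notin J_u$, then $B_j\subseteq S_p$ at the end of A1, so $u$ is full. In this case $h_u(B_j)=1$ would settle $p$, and Claim~\ref{settle} would give $f_u(B_j)<w_u/3$, a contradiction. So the term grows by at most $w_uh_u(B_j)\le w_uh_u(B_{j(u)})$, and only at full nodes.

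By Lemma~\ref{decay}, the retirements at nodes that are not full therefore have expected weight at most $2(6w_v+24w_v+6\Sigma)=O(w_v)$.
\end{proof}

Give each center $q$ of a narrow node $u$ the radius $r=3\e D_u(q)$. Call it \emph{blocked} if $|X^*_{\prec u}\cap B(q,5r)|>r$, and otherwise mark $B(q,r)$. Conditions (i) and (ii) of Theorem~\ref{marked} hold with $X=X^*$. For (iii), centers of the same node are far apart by construction. If $q'$ is a later center with $d(q,q')\le40\max\{r,r'\}$, then $r'\le120\e\max\{r,r'\}$ because $q\in F$, and so $r'\le r/10$. Thus the centers that are not blocked contribute at most $9\,\OPT/\e$ to $\E[\Narrow]$.

The balls $B(q,5r)$ of one node are disjoint. For $p\in B(q,5r)$ we have $B(q,r)\subseteq B(p,21\e D_u(p))$. So the radii of the blocked centers of $u$ sum to at most the length of the set
\[
\bigl\{p\in X^*_{\prec u}:\ h_u\bigl(B(p,21\e D_u(p))\bigr)>U_u/2\bigr\}.
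\]
Taking expectations, the blocked centers contribute at most
\[
\frac2{3\e}\sum_v\int_{X^*_v}\E\sum_{u\succ v}w_uh_u\bigl(B(p,21\e D_u(p))\bigr)\,dp .
\]
By Lemma~\ref{ring} this is $O(\sum_vw_v|X^*_v|)=O(\OPT)$. \qed

\section{Black-box distributions}\label{blackbox}

In the black-box setting the scenario tree is not listed. Given any node already seen, we may sample one of its children according to the true conditional distribution. We learn the child's price and, if it is a leaf, its terminals. The price at the top node is $1$, and each inflation factor $\sigma_v/\sigma_u$, for $v\in\ch(u)$, lies in $[1,\lambda]$ for a known $\lambda$. We have to act only at the nodes that are actually realized.

\begin{theorem}\label{bb}
For every fixed $k$ and every $\gamma\in(0,1)$, there is a black-box algorithm that always connects the terminals and has expected cost at most $(C+1)\OPT+\gamma$. Its running time is polynomial in the size of $G$, $\lambda$ and $\log(1/\gamma)$. Here $C$ is the constant of Theorem~\ref{main}, which does not depend on $k$.
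\end{theorem}

\begin{proof}
At node $u$ the algorithm needs $g_u/w_u$ for at most $n^2$ balls centered at vertices. It also needs at most $n^2$ values $\Lambda_u/w_u$, since $D(q)$ is always the distance from $q$ to some vertex. At a leaf these are known exactly. We first show how to estimate them elsewhere to within an additive $\eta$, with total failure probability $\xi$.

By duality, $\Lambda_u(Z,r)$ is the optimum of a multistage fractional set cover problem. One buys the $n$ sets $B(z,r)$, at price $w_v$ at node $v$, so as to cover the terminals in $Z$. For $x\in[0,1]^n$, let $w_vL_v(x)$ be the optimal cost from $v$ onward when $x$ has already been bought. Then $L_v$ takes values in $[0,n]$ and is 1-Lipschitz in the $\ell_1$ norm. At an internal node,
\[
L_v(x)=\min_{x\le y\le\mathbf 1}\Bigl(\|y-x\|_1+\E_{v'}\bigl[(\sigma_{v'}/\sigma_v)L_{v'}(y)\bigr]\Bigr),
\]
where $v'$ is a random child.

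Replace each expectation, recursively, by an average over $N$ sampled children. Let $\eta'=\eta/(k\lambda^k)$. Apply Hoeffding's inequality~\cite{Hoeffding63} on a grid of mesh $\eta'/(4\lambda n)$, with a union bound over the sampled nodes. For some $N$ polynomial in $n$, $\lambda^k$, $1/\eta$ and $\log(1/\xi)$, each average of the true functions is then within $\eta'$ of its expectation, uniformly in $y$. Errors grow by a factor of at most $\lambda$ per level, so the total error is at most $\eta$. The sampled problem is a linear program of size polynomial in $n$ and $N^k$. The values $g_u/w_u$ are estimated in the same way, with a single set and no purchase allowed at $u$.

Take $\eta=1/(20kn^2\lambda^k)$ and $\xi=\gamma/(k\lambda^k(1+|\Gamma|))$. Run the algorithm with the estimates, which are computed before $U_u$ is drawn, and add one rule. If at an internal node $U_u/2$ is within $\eta$ of one of the estimated values of $h_u$, then \emph{give up}: buy nothing until the last stage, and there connect all terminals by a 2-approximate Steiner tree.

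When the estimates at a node are accurate, (P1) and (P2) hold. If we also do not give up, then A2 finds exactly the true candidates. So until an estimate fails or we give up, the run coincides with that of an ideal algorithm, which uses exact values in A2 and whenever an estimate fails. The analysis of Section~\ref{algo} applies to the ideal algorithm, so this part costs at most $C\cdot\OPT$.

Whatever the scenario, we give up with probability at most $4\eta n^2k$. We then pay at most $2\lambda^k$ times the length of the scenario's optimal Steiner tree. The expectation of this length is at most $\OPT$, since all prices are at least $1$. So giving up costs at most $\OPT$ in expectation. Finally, an estimate fails with probability at most $k\xi$, and no run costs more than $\lambda^k|\Gamma|$. This contributes at most $\gamma$.
\end{proof}

\section{Scenario budgets}

Theorem~\ref{main} allows arbitrary node weights. By a standard argument, it therefore also protects each scenario individually. The resulting guarantee is in expectation over the algorithm's coins, like the per-scenario guarantees for two-stage facility location in~\cite{BS18}. Let $\cost_\ell(X)=\sum_{u\preceq\ell}\sigma_u|X_u|$.

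\begin{theorem}\label{budget}
Suppose that the scenario tree is given explicitly, with a budget $b_\ell>0$ for each leaf, and that some solution has $\cost_\ell\le b_\ell$ for all $\ell$. Then in expected polynomial time one can find a distribution over solutions with $\E[\cost_\ell(X)]=O(b_\ell)$ for every leaf $\ell$.
\end{theorem}

\begin{proof}
Let there be $m$ leaves. Given a distribution $y$ on the leaves, set
\[
w_u=\sigma_u\sum_{\ell\succeq u}\frac{y_\ell+1/m}{2b_\ell}.
\]
For these weights $\OPT\le1$. By repeating the algorithm we find a solution $X$ of cost at most $2C$. The ratios $\cost_\ell(X)/b_\ell$ then have $y$-average at most $4C$, and each is at most $4Cm$.

Run the multiplicative weights method with the leaves as experts and these ratios as gains. With gains in $[0,H]$ and rate $1/2$, the total gain of each expert is at most twice that of the method, plus $4H\ln m$~\cite{AHK12}. After $\lceil m\ln m\rceil+1$ rounds, every leaf therefore has average ratio at most $24C$. Output the uniform distribution on the solutions found.
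\end{proof}

\end{document}
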